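# Invariant almost complex structures without complex coordinates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that real analyticity is exactly the regularity needed for the Newlander–Nirenberg theorem on Hilbert manifolds, and that homogeneity is no substitute for it. For every Denjoy–Carleman class larger than the analytic one, we construct a transitive action of a complex Banach–Lie group on Hilbert space and an invariant torsion-free almost complex structure, both of that class, with no complex coordinates. An invariant connection restores integrability. We also construct a regular Fréchet–Lie group with complex Lie algebra that is not a complex Lie group.

## 1. Introduction

This paper determines how much regularity the Newlander–Nirenberg theorem [NN57] requires on Hilbert manifolds, and decides whether a transitive group of symmetries can replace that regularity. Beltiţă [Be05] proved that a real analytic almost complex structure on a Banach manifold comes from complex coordinates as soon as its torsion vanishes. We show that his hypothesis is optimal. Given any sequence with $\mu_j^{1/j}\nearrow\infty$, however slowly, there is a torsion-free structure on Hilbert space whose derivatives are locally $O(j!\,\mu_j)$ and which has no complex coordinates anywhere. Moreover, this structure is invariant under a transitive action of a complex Banach–Lie group (Theorem 11 and Corollary 12 below).

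The closest earlier counterexample is that of Patyi [Pa00], which builds on examples of Coeuré and Lempert (see [Le99]). It is of class $\mathcal C^\infty$ and is modelled on a sum of spaces $\ell_p^n$ with $p\to\infty$. Patyi left the Hilbert case open. Our example answers that question, but its point lies in the two additional properties: it belongs to any prescribed Gevrey or quasianalytic class other than the analytic one, and it is homogeneous.

Homogeneous spaces are the main application in [Be05], because of their role in representation theory. There the invariant complex structures on $G/H$ are classified by subalgebras of $\mathfrak g_{\mathbb C}$, under the assumption that $\mathfrak h$ is complemented in $\mathfrak g$. Goliński, Larotonda and Tumpach [GLT24] removed this assumption from the algebraic criterion for the vanishing of the torsion. To pass from that criterion to complex coordinates they appeal to the analytic theorem. Our example shows that analyticity is not automatic and cannot be omitted. It is a coset space that is a smooth Hilbert manifold but has no analytic structure making the quotient map analytic. So the problem of when $G/H$ is a manifold (see [AN09] and [GN26, §9.5]) has different answers in the smooth and analytic categories.

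Two further results mark the limits of the theory. If the Banach–Lie group preserves a connection, then torsion-free invariant structures are integrable, whether or not $\mathfrak h$ is complemented (Theorem 14). This covers homogeneous strong Kähler manifolds. For Fréchet–Lie groups, on the other hand, integrability fails even for bi-invariant structures on the group itself (Theorem 16). The Fréchet counterexamples known to us, such as [Le93], live on spaces of knots and similar objects.

The main construction is finite-dimensional. Consider a sum $\sum_a c_a\langle z,e_a\rangle^m$ over more almost orthogonal vectors than there are polynomials of degree $m$, and cut off the small terms. The result is far from every holomorphic function, yet each of its directional derivatives is very close to a holomorphic polynomial. These polynomials generate the symmetries. Several ingredients are borrowed. The passage from a $(0,1)$-form to an almost complex structure, and the summation of finite-dimensional blocks, follow [Pa00]. The vectors are the designs of [NW94] and [DV07]. The norm on the Lie algebra is a twisted sum in the spirit of [KP79].

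Section 2 contains the finite-dimensional estimates, Section 3 treats homogeneous spaces of Banach–Lie groups, and Section 4 treats Fréchet–Lie groups.

We write $B_X(r)$ for the open ball of radius $r$ about $0$ in a Banach space $X$, and $\mathcal B(X,Y)$ for the bounded real-linear maps. The real Fréchet derivatives of $h$ at $z$ are $h'_z$ and $h^{(j)}_z$, with their multilinear operator norms. The derivative of a holomorphic polynomial $p$ along $v$ is $D_vp$. Vector fields have the bracket $[a,b]_x=a'_x(b_x)-b'_x(a_x)$. Inner products are linear in the first variable.

## 2. General results

**Definition 1.** The *torsion* of a smooth almost complex structure $J$ is
$$\Omega(a,b)=J[Ja,b]+J[a,Jb]+[a,b]-[Ja,Jb].$$
In a chart, its value at $x$ is a continuous expression in $J_x,J'_x,a_x,b_x$ [Be05, Lemma 2]. A $\mathcal C^1$ map $F$ into a complex space is *$J$-holomorphic* if $F'\circ J=\mathrm iF'$. The structure is *integrable* if every point has a $J$-holomorphic chart.

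A *weight* is a sequence $\mu$ with $1=\mu_0\le\mu_1\le\mu_2^{1/2}\le\mu_3^{1/3}\le\cdots$. A smooth map $h$ between open subsets of Banach spaces is *of class $\mathcal C^\mu$* if every point has a neighborhood on which, for some $C$,
$$\|h^{(j)}\|\le C^{j+1}j!\,\mu_j\qquad(j\ge0).$$
If $\mu_j^{1/j}$ is bounded, these are the real analytic maps. Otherwise $\mu_j^{1/j}\to\infty$, and we call $\mu$ *nonanalytic*. Examples are the Gevrey weights $j!^{s}$, $s>0$, and the quasianalytic weight $(\log(j+\mathrm e))^j$.

**Theorem 2** ([Be05, Theorem 7]). *A real analytic almost complex structure with zero torsion on a real analytic Banach manifold is integrable, with real analytic $J$-holomorphic charts.*

**Lemma 3.** *Let $m\ge3$, $L=3m$ and $\gamma,\kappa\in(0,1]$. There are a finite-dimensional complex Hilbert space $E$ and finitely many unit vectors $e_a\in E$, $a\in A$, with the following properties, where $\ell_a=\langle\cdot,e_a\rangle$.*

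(i) *$|A|$ exceeds the dimension of the space of $m$-homogeneous holomorphic polynomials on $E$.*

(ii) *$\sum_{b\ne a}|\ell_b(e_a)|^L\le\kappa$ for every $a$, and $\sum_a|\ell_a(z)|^{2L}\le2\|z\|^{2L}$ for every $z$.*

(iii) *For a unit vector $v$, put $S(v)=\{a:|\ell_a(v)|\ge\gamma\}$. Then $\sum_{a\in S(v)}|\ell_a(z)|^2\le2\|z\|^2$ for every $z$.*

*Proof.* Let $q>2m$ be prime, let $E=\ell_2(\mathbb F_q^2)$, and let $A$ be the set of polynomials of degree at most $2m$ over $\mathbb F_q$. Let $e_a$ be $q^{-1/2}$ times the indicator function of the graph of $a$. Then $|A|=q^{2m+1}>(\dim E)^m$, which gives (i). For $a\ne b$ we have $|\langle e_a,e_b\rangle|\le\eta:=2m/q$. Choose $q$ so large that $|A|\eta^L\le\kappa$ and $3\eta\le\gamma^2$.

If unit vectors $x_a$, $a\in S$, have mutual inner products of modulus at most $1/|S|$, their Gram matrix has norm at most $2$. Hence
$$\sum_{a\in S}|\langle y,x_a\rangle|^2\le2\|y\|^2.\tag{1}$$
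The first inequality in (ii) is clear, and the second is (1) for $x_a=e_a^{\otimes L}$ and $y=z^{\otimes L}$.

Inequality (1) also applies to $x_a=e_a$ whenever $|S|\le3\gamma^{-2}$. If $|S(v)|>2\gamma^{-2}$, a subset of $S(v)$ with cardinality in $(2\gamma^{-2},3\gamma^{-2}]$ would violate (1) for $y=v$. Thus $|S(v)|\le2\gamma^{-2}$, and (iii) follows. ∎

The next lemma provides an analytic cutoff of the monomial $(k\zeta)^m$. Its width of analyticity does not depend on $m$. We put $c_0=25\cdot16^3$.

**Lemma 4.** *Let $k\ge1$, $m\ge3$, $L=3m$ and $\delta=1/(2c_0k)$. There are a constant $C=C(k,m)$ and a function $g$ on $\{(\zeta,\zeta')\in\mathbb C^2:|\zeta-\zeta'|<\delta\}$, holomorphic in $\zeta$ and antiholomorphic in $\zeta'$, with the following properties. Write*
$$\varrho^2=|\zeta|^2+|\zeta'|^2,\qquad dg(y)=y\,\partial_\zeta g+\bar y\,\partial_{\bar\zeta'}g\quad(y\in\mathbb C).$$

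(i) *$g(\mathrm e^{\mathrm it}\zeta,\mathrm e^{\mathrm it}\zeta)=\mathrm e^{\mathrm imt}g(\zeta,\zeta)$ for real $t$, and $|g(1/k,1/k)-1|\le1/4$.*

(ii) *If $\varrho\le2k$, then $|g|\le C\varrho^{2L}$ and $|dg(y)|\le C\varrho^{2L}|y|$.*

(iii) *$|dg(y)-mk^m\zeta^{m-1}y|\le2^{-m}\delta^{-2}\varrho\,|y|$.*

*Proof.* Define
$$\tau=\frac{\zeta\bar\zeta'}{\zeta\bar\zeta'+\delta^2},\qquad
\beta(t)=\sum_{j=L}^{2L}\binom{2L}{j}t^j(1-t)^{2L-j},\qquad g=k^m\zeta^m\beta(\tau).$$
Put $x=\varrho^2/(\varrho^2+\delta^2)$. Since $2\operatorname{Re}\zeta\bar\zeta'=\varrho^2-|\zeta-\zeta'|^2$, we have $|\zeta\bar\zeta'+\delta^2|\ge(\varrho^2+\delta^2)/2$. Therefore
$$|\tau|\le x,\qquad|1-\tau|\le2(1-x),\qquad|\zeta\,\partial_\zeta\tau|,\ |\zeta\,\partial_{\bar\zeta'}\tau|\le4x.$$
The binomial theorem and the identity $\beta'(t)=L\binom{2L}{L}t^{L-1}(1-t)^L$ give
$$|\beta(\tau)|\le8^Lx^L,\qquad|1-\beta(\tau)|\le16^L(1-x)^L,\qquad|\beta'(\tau)|\le L8^Lx^{L-1}(1-x)^L.$$
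At $\zeta=\zeta'=1/k$ we have $1-x\le k^2\delta^2=1/(4c_0^2)$, so (i) holds.

Since $m16^L+8L8^L\le c_0^m$ and $c_0k=1/(2\delta)$, differentiation of $g$ yields
$$|dg(y)|\le(2\delta)^{-m}\varrho^{m-1}x^L|y|,$$
$$|dg(y)-mk^m\zeta^{m-1}y|\le(2\delta)^{-m}\varrho^{m-1}(1-x)^L|y|.$$
Now (ii) follows from $x\le\varrho^2/\delta^2$. For (iii), use $1-x\le\min(1,\delta^2/\varrho^2)$, which implies $\varrho^{m-2}(1-x)^L\le\delta^{m-2}$. ∎

**Definition 5.** Let $E$ be a finite-dimensional complex Hilbert space. We denote by $\mathfrak a(E,m)$ the space of pairs $(v,p)$, where $v\in E$ and $p$ is a holomorphic polynomial on $E$ of degree less than $m$. We identify $(v,p)$ with the vector field $(z,W)\mapsto(v,p(z))$ on $E\times\mathbb C$. This makes $\mathfrak a(E,m)$ a nilpotent complex Lie algebra with
$$[(v,p),(v',p')]=(0,D_{v'}p-D_vp').$$

**Proposition 6.** *Let $K=4\mathrm ec_0$. For every integer $k\ge1$ and every $\varepsilon>0$ there are $E$, $m$, a norm on the complex space $\mathfrak a=\mathfrak a(E,m)$, and a real analytic function $u\colon E\to\mathbb C$ with $u(0)=0$, such that:*

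(a) *$\sup_{\|z\|=1/k}|u(z)-h(z)|\ge1/2$ for every $h$ holomorphic on a ball $B_E(s)$ with $s>1/k$.*

(b) *$\|[\xi,\xi']\|\le\|\xi\|\,\|\xi'\|/k$ for all $\xi,\xi'\in\mathfrak a$.*

(c) *The projection $\mathfrak a\to E$ maps the closed unit ball onto the closed unit ball.*

(d) *The map $\psi\colon E\to\mathcal B(\mathfrak a,\mathbb C)$ given by $\psi_z(v,p)=p(z)-u'_z(v)$ satisfies*
$$\|\psi^{(j)}_z\|\le\varepsilon(Kk)^jj!\qquad(\|z\|\le k/2,\ j\ge0).$$

*Proof.* $1^\circ$ *Choice of the data.* Put $\delta=1/(2c_0k)$ and choose $m\ge3$ with $3k\delta^{-2}2^{-m}\le\varepsilon/2$. Take $L$, $g$, $C$ from Lemma 4. Then choose $\gamma,\kappa\in(0,1]$ with
$$2^{L+2}Ck^{2L}\gamma\le\varepsilon/2,\qquad4\,m!\,k^{2m-2}\gamma\le\varepsilon/k,\qquad2^LC\kappa\le1/4,\tag{2}$$
and apply Lemma 3.

By Lemma 3(i) there are numbers $\lambda_a$ with $\sum|\lambda_a|=1$ such that $\sum\lambda_aP(e_a)=0$ for every $m$-homogeneous holomorphic polynomial $P$. Choose $c_a$ of modulus one with $c_a\lambda_a=|\lambda_a|$. Define
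$$u(z)=\sum_{a\in A}c_a\,g(\ell_a(z),\ell_a(z)),\qquad
p_v=mk^m\sum_{a\in S(v)}c_a\,\ell_a(v)\,\ell_a^{m-1}\quad(\|v\|=1).$$

$2^\circ$ *Proof of* (a). Lemma 4(i),(ii), Lemma 3(ii) and (2) give
$$|u(e_a/k)-c_a|\le1/4+2^LC\kappa\le1/2.$$
Hence $|\sum\lambda_au(e_a/k)|\ge1/2$. Let $P$ be the $m$-homogeneous part of $h$. Since $u(\mathrm e^{\mathrm it}z)=\mathrm e^{\mathrm imt}u(z)$, the function $u-P$ is the $m$-th Fourier coefficient of $u-h$ under rotations. So, with suprema over the sphere of radius $1/k$,
$$\sup|u-h|\ge\sup|u-P|\ge\Big|\sum_a\lambda_a(u-P)(e_a/k)\Big|\ge1/2.$$

$3^\circ$ *The derivative of $u$ along $v$ is close to $p_v$.* Let
$$\Delta=\{(z,z')\in B_E(k)\times B_E(k):\|z-z'\|<\delta\}.$$
For a unit vector $v$, define on $\Delta$
$$\chi(z,z')=p_v(z)-\sum_ac_a\,dg(\ell_a(v)),$$
where the $a$-th term is evaluated at $(\ell_a(z),\ell_a(z'))$. Let $\varrho_a$ be the corresponding value of $\varrho$. The function $\chi$ is holomorphic in $z$ and antiholomorphic in $z'$, and $\chi(z,z)=\psi_z(v,p_v)$.

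By Lemma 4(iii), Lemma 3(iii) and the Cauchy–Schwarz inequality, the indices in $S(v)$, together with $p_v$, contribute at most
$$2^{-m}\delta^{-2}\sum_{a\in S(v)}\varrho_a|\ell_a(v)|\le3k\delta^{-2}2^{-m}\le\varepsilon/2.$$
By Lemma 4(ii) and Lemma 3(ii), the other indices contribute at most
$$C\gamma\sum_a\varrho_a^{2L}\le2^{L+2}Ck^{2L}\gamma\le\varepsilon/2.$$
Thus $|\chi|\le\varepsilon$ on $\Delta$.

$4^\circ$ *The norm, and proofs of* (b) *and* (c). For a holomorphic polynomial $p$ put $|p|_k=\sum_jk^j\|p^{(j)}_0\|$. Then
$$\sup_{B_E(k)}|p|\le|p|_k,\qquad|D_vp|_k\le\|v\|\,|p|_k/k.\tag{3}$$
The set
$$\Sigma=\{(v,p_v):\|v\|=1\}\cup\{(0,p)\in\mathfrak a:|p|_k\le\varepsilon\}$$
is bounded, spans $\mathfrak a$, and is stable under scalars of modulus one. Give $\mathfrak a$ the norm whose closed unit ball is the closed convex hull of $\Sigma$. Then (c) is immediate, and it suffices to check (b) and (d) on $\Sigma$.

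For unit vectors $v,v'$, the terms indexed by $S(v)\cap S(v')$ cancel in $D_{v'}p_v-D_vp_{v'}$. What remains is
$$m(m-1)k^m\Big(\sum_{S(v)\setminus S(v')}-\sum_{S(v')\setminus S(v)}\Big)c_a\,\ell_a(v)\ell_a(v')\,\ell_a^{m-2}.$$
In the first sum $|\ell_a(v')|<\gamma$, and $\sum_{S(v)}|\ell_a(v)\ell_a(y)|\le2$ for every unit vector $y$. The second sum is symmetric. Since $m\ge3$, it follows that
$$|D_{v'}p_v-D_vp_{v'}|_k\le4\,m!\,k^{2m-2}\gamma\le\varepsilon/k.$$
This proves (b) for two generators of the first kind. The remaining cases follow from (3).

$5^\circ$ *Proof of* (d). By $3^\circ$ and (3), for every $\xi\in\Sigma$ the function $z\mapsto\psi_z(\xi)$ is the diagonal restriction of a function $\chi$ on $\Delta$ that is holomorphic in $z$, antiholomorphic in $z'$, and bounded by $\varepsilon$. Let $\|z\|\le k/2$ and let $y_1,\dots,y_j$ be unit vectors. The function
$$(t_1,\dots,t_j)\mapsto\chi\Big(z+\sum t_iy_i,\ z+\sum\bar t_iy_i\Big)$$
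is holomorphic for $|t_i|<\delta/(2j)$. By Cauchy's inequality, its mixed derivative at $0$ is at most $\varepsilon(2j/\delta)^j\le\varepsilon(Kk)^jj!$ in modulus. ∎

## 3. The case of homogeneous spaces

**Definition 7.** A Banach manifold $M$ is a *homogeneous space* of a Banach–Lie group $G$ if $G$ acts smoothly and transitively on $M$ and the orbit maps $G\to M$ have surjective differentials. As in [GLT24], the kernels need not be complemented.

**Notation 8.** Fix a nonanalytic weight $\mu$. For each $k\ge1$ apply Proposition 6 with
$$\varepsilon_k=2^{-k}\inf_{j\ge0}\mu_j(Kk)^{-j}>0,$$
and denote the resulting objects by $E_k$, $\mathfrak a_k$, $u_k$, $\psi_k$. Form the $\ell_2$-sums
$$X=\Big(\bigoplus_kE_k\Big)_2,\qquad\mathfrak g=\Big(\bigoplus_k\mathfrak a_k\Big)_2,\qquad\text{and put }M=X\times\mathbb C.$$
For $\xi=((v_k,p_k))_k\in\mathfrak g$ we always write $v=(v_k)_k\in X$. The projection $\xi\mapsto v$ maps the unit ball onto the unit ball. Let $\mathbf e=(0,1)\in\mathfrak a_1$. Let $X_n$ and $\mathfrak g_n$ be the sums of the first $n$ summands, and $M_n=X_n\times\mathbb C$.

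By Proposition 6(b), $\mathfrak g$ is a complex Banach–Lie algebra under the componentwise bracket. On $\mathfrak g_n$ the Baker–Campbell–Hausdorff series is a polynomial. On the sum of the remaining summands the bracket has norm at most $1/n$, so the series converges there for $\|\xi\|+\|\xi'\|<n\log2$. Since $n$ is arbitrary, the componentwise Baker–Campbell–Hausdorff product is holomorphic on all of $\mathfrak g\times\mathfrak g$. It makes $\mathfrak g$ a complex Banach–Lie group, which we call $G$.

Finally, define
$$\Psi_z(\xi)=\sum_k(\psi_k)_{z_k}(\xi_k),\qquad f_z(v)=\sum_k(\bar\partial u_k)_{z_k}(v_k),$$
$$\alpha(\xi,(z,w))=\Big(z+v,\ w+\int_0^1\Psi_{z+tv}(\xi)\,dt\Big),\qquad
J_{(z,w)}(y,s)=(\mathrm iy,\ \mathrm is+2\mathrm if_z(y)),$$
and $\pi(\xi)=\alpha(\xi,0)$.

**Proposition 9.** *The maps $\alpha$ and $J$ are well defined and of class $\mathcal C^\mu$. The map $\alpha$ is an action that makes $M$ a homogeneous space of $G$, and $\pi$ is open. Moreover, $J$ is an invariant almost complex structure with zero torsion, and $\pi'\circ\mathrm i=J\circ\pi'$.*

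*Proof.* $1^\circ$ *Regularity.* Let $\|z\|\le R$. For $k\ge2R$, the $j$-th derivative of the $k$-th term of $\Psi$ has norm at most $2^{-k}j!\mu_j$. The finitely many other terms are real analytic functions of finitely many variables. So $\Psi\colon X\to\mathcal B(\mathfrak g,\mathbb C)$ is smooth, and
$$\|\Psi^{(j)}_z\|\le C_R\,j!\,\mu_j\qquad(\|z\|\le R,\ j\ge0).$$
Term by term we have $f_z(v)=-\frac12(\Psi_z(\xi)+\mathrm i\Psi_z(\mathrm i\xi))$. By Proposition 6(c), the series for $f$ therefore satisfies the same bounds, so $J$ is of class $\mathcal C^\mu$. So is $\alpha$, by the Leibniz rule and $\mu_{j-1}\le\mu_j$. Since $f_z$ is conjugate-linear, $J^2=-\mathrm{id}$.

$2^\circ$ *The identities.* On $M_n$ put $W=w+\sum_{k\le n}u_k(z_k)$. The subspace $M_n$ is $J$-invariant, and $z$ and $W$ are $J$-holomorphic on it. Thus $(z,W)$ are global complex coordinates on $M_n$. For $\xi\in\mathfrak g_n$, the map $\alpha(\xi,\cdot)$ reads in these coordinates
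$$(z,W)\mapsto\Big(z+v,\ W+\sum_{k\le n}\int_0^1p_k(z_k+tv_k)\,dt\Big).$$
This is the time-one flow of the complete holomorphic vector field $(v,\sum_kp_k(z_k))$, which depends on $\xi$ by a Lie algebra homomorphism. Hence $\alpha$ restricts to a holomorphic action of the simply connected nilpotent group $\mathfrak g_n$ on $M_n$.

The action law, the invariance of $J$, the equation $\Omega=0$ and the equation $\pi'\circ\mathrm i=J\circ\pi'$ therefore hold for points and vectors in $\mathfrak g_n$ and $M_n$. All four are identities between continuous maps, so they hold everywhere by density.

$3^\circ$ *Transitivity.* We have $\Psi_z(\mathbf e)=1$ for all $z$. So the bounded linear map $\Lambda(\xi)=(v,\Psi_0(\xi))$ is onto $M$, and the function
$$b(\xi)=\int_0^1(\Psi_{tv}-\Psi_0)(\xi)\,dt$$
is invariant under translations by $\mathbb C\mathbf e$. It follows that $\xi\mapsto\xi+b(\xi)\mathbf e$ is a diffeomorphism of $\mathfrak g$. Since $\pi(\xi)=\Lambda(\xi+b(\xi)\mathbf e)$, the map $\pi$ is open and onto, and its differentials are onto. ∎

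**Lemma 10.** *Let $F$ be a complex-valued function on an open subset of $M$ such that $F\circ\pi$ is real analytic. Then $F$ is locally constant on each line $\{z\}\times\mathbb C$.*

*Proof.* $1^\circ$ Since $\pi(\xi+\lambda\mathbf e)=\pi(\xi)+(0,\lambda)$, the function $F$ is real analytic on these lines. It suffices to show $\partial F/\partial w=0$, because the same argument applies to $\bar F$. The action commutes with translations in $w$. So we may work at $0$, assume $F(0)=0$, and suppose for a contradiction that $\partial F/\partial w(0)\ne0$.

Expand $\Phi=F\circ\pi$ at $0$ into real homogeneous polynomials $\Phi_n$, and put
$$\Phi^+(\xi)=\sum_n\frac1{2\pi}\int_0^{2\pi}\mathrm e^{-\mathrm int}\,\Phi_n(\mathrm e^{\mathrm it}\xi)\,dt.$$
This function is holomorphic near $0\in\mathfrak g$. On a finite-dimensional complex subspace, it is obtained by deleting all monomials that contain a conjugate variable. That operation commutes with composition by holomorphic maps fixing $0$.

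The derivative of $\Phi^+$ at $0$ along $\mathbf e$ is $\partial F/\partial w(0)\ne0$. By the implicit function theorem there is a holomorphic function $\sigma$ on a ball $B_{\mathfrak g}(s)$ such that
$$\sigma(0)=0,\qquad\Phi^+(\xi+\sigma(\xi)\mathbf e)=0.$$
Let $\pi_2$ be the second component of $\pi$. Shrink $s$ so that $|\sigma|+|\pi_2|\le1/4$ on this ball.

$2^\circ$ Fix $k\ge2$ with $k>1/s$. For $\xi=(v,p)\in\mathfrak a_k$ put $I(\xi)=\int_0^1p(tv)\,dt$. This is a holomorphic function of $\xi$, and
$$\pi(\xi+\lambda\mathbf e)=(v,\ \lambda+I(\xi)-u_k(v)).\tag{4}$$
Consequently, near the origin of $\mathfrak a_k\oplus\mathbb C\mathbf e$,
$$\Phi(\xi+\lambda\mathbf e)=\Phi\big((v,0)+(\lambda+I(\xi))\mathbf e\big).$$
By $1^\circ$ the same identity holds for $\Phi^+$. Uniqueness in the implicit function theorem then gives $\sigma(\xi)+I(\xi)=\sigma((v,0))$ for $\xi\in\mathfrak a_k$ near $0$.

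By the identity theorem, the derivatives of $\sigma+I$ in the $p$-directions vanish on the whole convex set $B_{\mathfrak a_k}(s)$. So on this set $\sigma(\xi)+I(\xi)=h(v)$ for a holomorphic function $h$. By Proposition 6(c), $h$ is defined on all of $B_{E_k}(s)$. Now (4) gives
$$|h(v)-u_k(v)|=|\sigma(\xi)+\pi_2(\xi)|\le1/4\qquad(v\in B_{E_k}(s)),$$
which contradicts Proposition 6(a). ∎

We can now state the main result.

**Theorem 11.** *For every nonanalytic weight $\mu$ there are a connected complex Banach–Lie group $G$, modelled on a separable reflexive space, a closed abelian complex Lie subgroup $H$, and an almost complex structure $J$ on a separable Hilbert space $M=X\times\mathbb C$ with the following properties.*

(i) *$M$ is a homogeneous space of $G$, and the orbit map $\pi$ of $0$ induces a homeomorphism $G/H\to M$.*

(ii) *The action and $J$ are of class $\mathcal C^\mu$. The structure $J$ is invariant, has zero torsion, and is induced by the complex structure of $\mathfrak g$.*

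(iii) *Every $J$-holomorphic function on an open subset of $M$ is locally constant on the lines $\{z\}\times\mathbb C$. In particular, no point has a $J$-holomorphic chart.*

(iv) *The set $G/H$ has no structure of real analytic Banach manifold for which $G\to G/H$ is real analytic.*

*Proof.* Take the objects of Notation 8. The isotropy group of $0$ is
$$H=\{\xi:v=0,\ \Psi_0(\xi)=0\}.$$
On $\{v=0\}$ the bracket vanishes and $\Psi_0(\xi)=\sum_kp_k(0)$ is complex linear. Hence $H$ is a closed abelian complex Lie subgroup. Assertions (i) and (ii) are Proposition 9.

If $F$ is $J$-holomorphic, then $F\circ\pi$ is holomorphic by Proposition 9, so Lemma 10 gives (iii). A chart of a structure as in (iv) would have a domain that is open in $M$. By Lemma 10, applied to its compositions with continuous linear functionals, it would be constant on a disc. This is impossible. ∎

**Corollary 12.** *For a weight $\mu$, the following assertions are equivalent.*

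(i) *$\sup_j\mu_j^{1/j}<\infty$, that is, $\mathcal C^\mu$ is the real analytic class.*

(ii) *Every torsion-free almost complex structure of class $\mathcal C^\mu$ on an open subset of a Banach space is integrable.*

(iii) *Assertion* (ii) *holds for the structures on separable Hilbert space that are invariant under a transitive $\mathcal C^\mu$ action of a Banach–Lie group.*

*Proof.* Theorem 2 gives (i)$\Rightarrow$(ii), the implication (ii)$\Rightarrow$(iii) is trivial, and Theorem 11 gives (iii)$\Rightarrow$(i). ∎

**Remark 13.** Let $\mathfrak g^+\subset\mathfrak g_{\mathbb C}$ be the $\mathrm i$-eigenspace of the complex structure of $\mathfrak g$ in Theorem 11. Then $\mathfrak k=\mathfrak g^++\mathfrak h_{\mathbb C}$ is a closed $\operatorname{Ad}(H)$-invariant subalgebra with $\mathfrak k+\overline{\mathfrak k}=\mathfrak g_{\mathbb C}$ and $\mathfrak k\cap\overline{\mathfrak k}=\mathfrak h_{\mathbb C}$. These are exactly the algebraic conditions in [Be05, Theorem 15]. Thus the complement to $\mathfrak h$ assumed there cannot be replaced by the assumption that $G/H$ is a smooth homogeneous space.

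An invariant connection can replace the complement. The proof adapts the classical description of a connection in normal coordinates (see [KN63]).

**Theorem 14.** *Let $M$ be a homogeneous space of a Banach–Lie group $G$. Suppose that $G$ preserves a smooth affine connection on $M$, for instance the Levi-Civita connection of an invariant strong Riemannian metric. Then every smooth invariant almost complex structure $J$ on $M$ with zero torsion is integrable.*

*Proof.* $1^\circ$ Replace the connection $\nabla$ by its symmetric part. Fix $o\in M$ and put $V=T_oM$. For $\xi\in\mathfrak g$ let $\xi_M$ be the induced vector field, and let $A_\xi=(\nabla\xi_M)_o\in\mathcal B(V,V)$. The map $\xi\mapsto A_\xi$ is bounded and linear.

Let $T$ be a smooth invariant field of $n$-linear maps $(TM)^n\to TM$. Its Lie derivative along $\xi_M$ vanishes, so at $o$
$$(\nabla_{\xi_M}T)(y_1,\dots,y_n)=A_\xi T(y_1,\dots,y_n)-\sum_iT(y_1,\dots,A_\xi y_i,\dots,y_n).$$
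By the open mapping theorem, every $y\in V$ equals $\xi_M(o)$ for some $\xi$ with $\|\xi\|\le C_1\|y\|$. Hence $\|(\nabla T)_o\|\le C_2(n+1)\|T_o\|$, with $C_2$ independent of $T$ and $n$. Since $\nabla T$ is again invariant, induction gives
$$\|(\nabla^jT)_o\|\le C_2^j\,\frac{(n+j)!}{n!}\,\|T_o\|.\tag{5}$$

$2^\circ$ Let $\operatorname{Exp}$ be the exponential map of $\nabla$ at $o$, which is a smooth local diffeomorphism. Let $P_v$ be parallel transport along $\operatorname{Exp}(tv)$, $0\le t\le1$, and let $\widehat T(v)$ be the pull-back of $T_{\operatorname{Exp}v}$ by $P_v$.

A $\mathcal C^1$ map with surjective differential at a point is open at that point [Gr50]. So for all small $v$ we can write $\operatorname{Exp}v=g\cdot o$, with $g$ so close to $1$ that $P_v^{-1}\circ T_og$ and its inverse have norm at most $2$. Invariance then gives
$$\|\widehat{\nabla^jT}(v)\|\le2^{n+j+1}\|(\nabla^jT)_o\|.$$
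The $j$-th derivative of $t\mapsto\widehat T(tv)$ is $\widehat{\nabla^jT}(tv)$ with $v$ inserted $j$ times. By (5) and Taylor's formula, near $0$,
$$\widehat T(v)=\sum_j\frac1{j!}(\nabla^jT)_o(v,\dots,v;\,\cdot\,).$$
Thus $\widehat T$ is real analytic near $0$. This applies to $J$ and to the curvature $R$.

$3^\circ$ Put $\theta_v=P_v^{-1}\circ T_v\operatorname{Exp}$. The Jacobi equation says that $\theta_v=Y(1)$, where
$$Y''(t)y=\widehat R(tv)(v,Y(t)y)\,v,\qquad Y(0)=0,\quad Y'(0)=\mathrm{id}.$$
This linear equation depends analytically on $v$, hence so does $\theta_v$. In the normal chart, $J$ is $v\mapsto\theta_v^{-1}\widehat J(v)\theta_v$, which is real analytic. Theorem 2 now provides a $J$-holomorphic chart at $o$. ∎

## 4. The case of Fréchet–Lie groups

A real Banach–Lie group whose Lie algebra is complex, with complex-linear adjoint action, is a complex Lie group. We show that this fails for Fréchet–Lie groups. Smoothness and regularity are understood in Milnor's sense (see [Ne06]). We combine the Calabi–Eckmann quotient [CE53] with a contractible group of units, a device related to [DL66]. The homotopy in the next lemma goes back to Cuntz [Cu81].

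Let $\mathcal O_2$ be the universal $C^*$-algebra generated by isometries $s_1,s_2$ with $s_1s_1^*+s_2s_2^*=1$. Let $\mathcal R$ be the $*$-subalgebra they generate.

**Lemma 15.** *There are Banach algebras $\mathcal O_2=\mathcal A_0\supset\mathcal A_1\supset\cdots\supset\mathcal R$, continuously included and inverse-closed in $\mathcal O_2$, with the following property. For the Fréchet algebra $\mathcal A=\bigcap_n\mathcal A_n$, there is a holomorphic map $\sigma\colon\mathcal A^\times\to\mathcal C^1([0,1],\mathcal A^\times)$ such that $\sigma(a)(0)=1$ and $\sigma(a)(1)=a$.*

*Proof.* $1^\circ$ A self-adjoint unitary $r\in\mathcal R$ is joined to $1$ by the unitaries $r_t=\frac12(1+r)+\frac12\mathrm e^{\mathrm i\pi t}(1-r)$. Take $r=\sum_{i,j}s_is_js_i^*s_j^*$, and define endomorphisms $\varphi_t$ of $\mathcal O_2$ by $\varphi_t(s_i)=r_ts_i$. Then
$$\varphi_0=\mathrm{id},\qquad\varphi_1(a)=s_1as_1^*+s_2as_2^*.$$
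Let $\mathcal A_{n+1}$ consist of those $a\in\mathcal A_n$ for which $t\mapsto\varphi_t(a)$ belongs to $\mathcal C^1([0,1],\mathcal A_n)$, with the norm of this path. It is a Banach algebra, and it is inverse-closed by induction. It contains $\mathcal R$, because for $a\in\mathcal R$ the path is smooth and lies in a finite-dimensional subspace of $\mathcal R$. Thus $\mathcal A^\times$ is open in $\mathcal A$ and is a complex Lie group, and $\varphi\colon\mathcal A\to\mathcal C^1([0,1],\mathcal A)$ is continuous and linear.

$2^\circ$ For holomorphic maps $F_0,F_1\colon\mathcal A^\times\to\mathcal A^\times$, write $F_0\sim F_1$ if they are the endpoints of a holomorphic map $\mathcal A^\times\to\mathcal C^1([0,1],\mathcal A^\times)$. The maps $F\sim1$ form a normal subgroup under pointwise multiplication, and the classes of $\sim$ are its cosets.

For an isometry $s\in\mathcal R$, put $j_s(a)=sas^*+1-ss^*$. If $s$ and $s'$ have orthogonal ranges, then $j_s$ and $j_{s'}$ are conjugate by the self-adjoint unitary $s's^*+ss'^*+1-ss^*-s's'^*$. Hence $j_s\sim j_{s'}$. In particular $j_{s_1}$, $j_{s_2}$, $j_{s_1s_1}$ and $j_{s_1s_2}$ have one and the same class $x$. Now
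$$j_{s_1}\sim j_{s_1}\circ\varphi_1=j_{s_1s_1}\,j_{s_1s_2},$$
so $x=x^2$ and $x=1$. Therefore $\mathrm{id}\sim\varphi_1=j_{s_1}j_{s_2}\sim1$. ∎

**Theorem 16.** *There is a regular real Fréchet–Lie group $G$, diffeomorphic to a Fréchet space, whose Lie algebra is complex with complex-linear adjoint action, and which has the following property. The associated bi-invariant almost complex structure $J$ is smooth and has zero torsion, but no nonempty open subset of $G$ admits an injective $J$-holomorphic map into a complex locally convex space.*

*Proof.* $1^\circ$ Let $\mathcal P$ be the complex Lie group of $\mathcal C^1$ paths in $\mathcal A^\times$ starting at $1$, and let $\mathcal L$ be its subgroup of loops. The map $\gamma\mapsto\gamma^{-1}\gamma'$ is a biholomorphism of $\mathcal P$ onto $\mathcal C([0,1],\mathcal A)$. Its inverse is obtained by solving a linear differential equation in each $\mathcal A_n$. By Lemma 15, $(a,\gamma)\mapsto\sigma(a)\gamma$ is a biholomorphism $\mathcal A^\times\times\mathcal L\to\mathcal P$.

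$2^\circ$ Let $Z=\{(\mathrm e^t,\mathrm e^{\mathrm it}):t\in\mathbb C\}$, a central subgroup of $\mathcal A^\times\times\mathcal A^\times$, and let $Q$ be the quotient group. Fix a state $\omega$ of $\mathcal O_2$. The smooth function
$$\nu(a,b)=\tfrac12\log\omega(a^*a)-\tfrac{\mathrm i}2\log\omega(b^*b)$$
satisfies $\nu(\mathrm e^ta,\mathrm e^{\mathrm it}b)=\nu(a,b)+t$. So $Z\cong\mathbb C$ acts freely and properly. Near $(1,1)$, the hyperplane $\omega(a)=1$ is a holomorphic slice.

Hence $Q$ is a complex Fréchet–Lie group, and $\nu$ gives a diffeomorphism $\mathcal A^\times\times\mathcal A^\times\cong Q\times\mathbb C$. Moreover, $Q$ contains the compact complex curve
$$T=(\mathbb C^\times)^2/Z\cong\mathbb C/(2\pi\mathbb Z+2\pi\mathrm i\mathbb Z).$$
By $1^\circ$, the complex Lie group $N=Q\times\mathbb C\times\mathcal L\times\mathcal L$ is diffeomorphic to a Fréchet space $V$. It is regular: the evolution equation is solved in the Banach algebras $\mathcal A_n$ and $\mathcal C^1([0,1],\mathcal A_n)$, and for $Q$ by lifting and projecting.

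$3^\circ$ Give $G=N^{\mathbb N}$ the global chart $G\cong V^{\mathbb N}$. The group operations, the evolution map and the product almost complex structure $J$ are smooth, because they act componentwise. For the same reason the Lie algebra is complex, and $J$ is bi-invariant with zero torsion.

Every nonempty open subset of $G$ contains a set in which one coordinate ranges over all of $N$ and the others are fixed. It therefore contains a $J$-holomorphically embedded copy of $T$. By the maximum principle and the Hahn–Banach theorem, every $J$-holomorphic map into a locally convex space is constant on that copy. ∎
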